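\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\epsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\title[The global centre-stable manifold]{The Global Centre-Stable Manifold\\ of the Focussing Cubic NLS in $\R^{1+3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mc M$ be the set of all data in $H^1(\R^3)$ for which the solution of
\[
i\psi_t+\Delta\psi=-|\psi|^2\psi
\]
decouples, as $t\to\infty$, into one ground state standing wave and a free wave of any size. We prove that $\mc M$ is a connected $C^1$ hypersurface. Near each of its points, the solutions on one side scatter and those on the other side blow up in finite time. No symmetry, spatial decay or smallness is assumed.

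We also remove the radial assumption from the Nakanishi--Schlag classification of solutions slightly above the ground state energy. In $\dot H^{1/2}$, we show that one side of Beceanu's critical manifold scatters and that blow-up data accumulate at the manifold from the other side.

The main step is a one-pass theorem for nonradial solutions carrying large radiation. It rests on a screened version of B.~Yang's solution-dependent virial weight.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
We study the equation
\be\label{NLS}
i\psi_t+\Delta\psi=-|\psi|^2\psi,\qquad (t,x)\in\R\times\R^3 .
\ee
Let $\phi$ be the positive radial $H^1$ solution of $-\Delta\phi+\phi=\phi^3$. For $\pi=(\alpha,\xi)\in(0,\infty)\times\R^3$ put $\phi_\pi=e^{i\xi\cdot x}\alpha\phi(\alpha x)$. Let $G$ be the group of maps $\fg f=e^{i\gamma}f(\cdot-y)$. The functions $\fg\phi_\pi$ are the standing waves.

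Each $\psi(0)\in H^1$ generates a solution on a maximal forward interval $[0,T_+)$. We single out three disjoint subsets of $H^1$:
\begin{itemize}
\item $\mc B$ (\emph{blow-up}): $T_+<\infty$.
\item $\mc S$ (\emph{scattering}): $T_+=\infty$ and $\psi(t)=e^{it\Delta}f+o_{H^1}(1)$ for some $f\in H^1$.
\item $\mc M$: $T_+=\infty$ and, for some $\pi$, $f\in H^1$ and $\fg(t)\in G$,
\be\label{defM}
\psi(t)=\fg(t)\phi_\pi+e^{it\Delta}f+o_{H^1}(1)\quad\text{as }t\to\infty .
\ee
\end{itemize}
All three are invariant under the flow, under $G$, and under scaling and Galilean boosts.

\begin{theorem}[Main result]\label{main}
The set $\mc M$ is a connected, embedded $C^1$ submanifold of $H^1(\R^3)$ of codimension one. Every point of $\mc M$ has a neighborhood $U$ in $H^1$ such that $U\setminus\mc M$ has exactly two components, one contained in $\mc S$ and the other in $\mc B$.
\end{theorem}

The conserved mass, energy and momentum are
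\[
M(u)=\|u\|_2^2,\qquad E(u)=\tfrac12\|\nabla u\|_2^2-\tfrac14\|u\|_4^4,\qquad P(u)=\Ima\int\bar u\nabla u .
\]

\begin{theorem}\label{nine}
There is $\eps_0>0$ such that every $\psi_0\in H^1(\R^3)$ with
\[
M(\psi_0)E(\psi_0)-\tfrac12|P(\psi_0)|^2<M(\phi)E(\phi)+\eps_0
\]
belongs to $\mc S\cup\mc B\cup\mc M$. The same trichotomy holds for negative times. All nine combinations of forward and backward behavior occur in every neighborhood of $\phi$.
\end{theorem}

The third result concerns the critical manifold $\mc N\subset\dot H^{1/2}$ of \cite{Bec2}, recalled below.

\begin{theorem}\label{crit}
There is a neighborhood $U$ of $\phi$ in $\dot H^{1/2}(\R^3)$ which $\mc N$ divides into two components $U_\pm$, such that:
\begin{enumerate}
\item every solution starting in $U_-$ is global for $t\ge0$ and scatters in $\dot H^{1/2}$;
\item $U\cap\mc N\cap H^1\subset\mc M$, and every point of $U\cap\mc N$ is a limit in $\dot H^{1/2}$ of points of $U_+\cap\mc B$.
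\end{enumerate}
\end{theorem}

One would like to know that \emph{all} solutions starting in $U_+$ blow up. We do not prove this. Our argument needs a bound on the energy of the collapsing part of the solution, and a perturbation that is small in $\dot H^{1/2}$ can carry arbitrarily large energy.

\subsection{Background}
Local invariant manifolds for semilinear equations go back to Bates, Jones \cite{BJ}, whose theory was applied to Schr\"odinger equations in \cite{GJLS}. Schlag \cite{Sch} constructed a codimension-one Lipschitz manifold of asymptotically stable solutions of \eqref{NLS} in $H^1\cap W^{1,1}$. Beceanu \cite{Bec1} obtained such a manifold in $\Sigma=H^1\cap|x|^{-1}L^2$ and showed that it is invariant for short times. Both papers assume that the linearized operator has no embedded eigenvalues, which has since been proved (see Section \ref{spec}).

Beceanu \cite{Bec2} then constructed an invariant real-analytic manifold $\mc N$ near the standing waves in $\dot H^{1/2}$, and asked for the global object of which it is a piece. We use the following part of \cite[Theorem 1.1]{Bec2}, and only for Theorem \ref{crit}: $\mc N$ is a real-analytic hypersurface through $\phi$, its points generate solutions defined for all $t\ge0$, and
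\be\label{bec}
\sup_{t\ge0}\dist_{\dot H^{1/2}}(\psi(t),G\phi)\to0\quad\text{as }\psi(0)\to\phi\text{ within }\mc N .
\ee

These constructions are local, and they do not determine the eventual fate of solutions off the manifold. Theorem \ref{main} identifies the global object in the energy space and describes both of its sides. In particular $\mc M\cap\Sigma$ is a $C^1$ hypersurface of $\Sigma$, invariant for all positive times. By Theorem \ref{nine}, near the standing waves it contains the manifold of \cite{Bec1}. We make no claim of analyticity for $\mc M$.

Global centre-stable manifolds, with large radiation, are known for some energy-critical wave equations; see Krieger, Nakanishi, Schlag \cite{KNS} and Jia, Liu, Schlag, Xu \cite{JLSX}.

\subsection{The result of Nakanishi and Schlag}
Scattering below the threshold $M(\phi)E(\phi)$ was studied in \cite{HR,DHR}, and the dynamics at the threshold by Duyckaerts, Roudenko \cite{DR1}. For \emph{radial} data, Nakanishi, Schlag \cite{NS} proved the classification in Theorem \ref{nine}, and Theorem \ref{main} in a small neighborhood of the standing waves. Their key step is a one-pass theorem: a solution that leaves a neighborhood of the standing waves cannot come back. Its proof uses a truncated virial identity, whose error is controlled by the radial Sobolev inequality. As far as we know, the nonradial case has remained open, and so has the radial case with large radiation.

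\subsection{The result of Yang}
Recently B.~Yang \cite{Yang} proved, without symmetry or finite variance, that $M(\psi)E(\psi)<M(\phi)E(\phi)$ and $\|\psi\|_2\|\nabla\psi\|_2>\|\phi\|_2\|\nabla\phi\|_2$ imply blow-up in finite time; see also \cite{LiuYang}. He builds a virial weight from the mass of $\psi$ on coordinate planes. He uses a projection onto a convex set, so that the time derivative of the weight has a good sign, and then averages logarithmically over a level parameter. These three ideas are his, and Section \ref{vir} is based on them.

The error in Yang's inequality is a small multiple of $\|\nabla\psi\|_2^2$. Below the threshold it is absorbed by the virial functional
\[
K(u)=\|\nabla u\|_2^2-\tfrac34\|u\|_4^4 .
\]
Near $\mc M$ this fails, since $K(\phi)=0$ and since the radiation adds a positive amount to $K$.

\subsection{Current paper}
We subtract the radiation and prove a virial inequality whose error is proportional to the distance
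\[
d(u)=\dist_{H^1}(u,G\phi).
\]
For $B\ge1$ and $0<\eps\le1$, let $\mc W(B,\eps)$ be the set of free waves $w(t)=e^{it\Delta}w(0)$, $t\ge0$, with $w(0)$ a Schwartz function, such that
\be\label{defW}
\|w(0)\|_{H^1}\le B,\qquad \|w\|_{(L^1_t\cap L^\infty_t)W^{2,\infty}_x}\le\eps,\qquad \int_\Pi\big(|w(t)|^2+|\nabla w(t)|^2\big)\le\eps^2
\ee
for all $t\ge0$ and all planes $\Pi$ orthogonal to a coordinate axis. If $f$ is a Schwartz function with $\|f\|_{H^1}\le B$, then $e^{i(T+t)\Delta}f\in\mc W(B,\eps)$ for large $T$, by the dispersive estimates in dimensions three and one.

\begin{proposition}\label{virial}
Let $B\ge1$ and $\theta>0$. There are $C_1,\eta_0>0$ such that for each $\eta\in(0,\eta_0)$ there exist $\eps>0$ and a continuous function $A:H^1\to\R$ with the following property. If $\psi$ solves \eqref{NLS} with $M(\psi),|E(\psi)|\le B$, if $w\in\mc W(B,\eps)$, and if $u=\psi-w$, then on $[0,T_+)$
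\begin{align}
|A(\psi)|&\le C_1\eta^{-1}\big(d(u)+\eta^2\big),\label{V1}\\
\frac d{dt}A(\psi)&\le 2K(u)+\theta\,(1+\|\nabla u\|_2)\big(d(u)+\eta^2\big),\label{V2}
\end{align}
the latter in the sense of distributions.
\end{proposition}

Our weight differs from Yang's in being screened, so that it is negligible on dispersed waves. We estimate it through the $L^1$ contraction property of an obstacle problem.

Proposition \ref{virial} gives the one-pass theorem on the blow-up side. On the other side we use compactness and \cite{DR1}. The manifold is then found by bisection, as in \cite{KNS}, and its regularity comes from an invariant cone, as in \cite{BJ}.

\subsection{Linear estimates}
All function spaces are regarded as real, with $\langle f,g\rangle=\Rea\int f\bar g$. Linearizing \eqref{NLS} at $e^{it}\phi$ leads to
\[
Lr=(1-\Delta)r-2\phi^2r-\phi^2\bar r,\qquad \mc H=-iL .
\]
Let $P_c$ be the projection on the continuous spectrum of $\mc H$. The next estimate is essentially due to Beceanu \cite{Bec2,Bec3}. Section \ref{lin} proves it in the form that we need.

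\begin{proposition}\label{strich}
There is $\eps_*>0$ such that, if $r\in C([0,T];L^2)$ solves
\[
r_t=\mc Hr+i\beta_0(t)r+\beta(t)\cdot\nabla r+F
\]
with $\beta_0,\beta$ real and $|\beta_0|+|\beta|\le\eps_*$, then, uniformly in $T$,
\[
\|r\|_{L^2_tL^6_x}\le C\big(\|r(0)\|_2+\|F\|_{L^2_tL^{6/5}_x}+\|(1-P_c)r\|_{L^2_tL^2_x}\big).
\]
\end{proposition}

\section{Proof of the Nonlinear Results}
\subsection{Formulation of the problem}
By the inequalities of H\"older and Sobolev,
\be\label{tri}
\|f_1f_2f_3\|_{W^{1,6/5}}\le C\|f_1\|_{H^1+W^{1,\infty}}\|f_2\|_{H^1}\|f_3\|_{H^1}.
\ee
With the endpoint Strichartz estimate \cite{KT}, this gives the local theory in $H^1$. Solutions are unique in $L^\infty_tH^1$, lie locally in $L^2_tW^{1,6}_x$, depend smoothly on the data, and satisfy $\|\nabla\psi(t)\|_2\to\infty$ if $T_+<\infty$. The equation is also locally well posed in $\dot H^{1/2}$, with smooth dependence on the data and persistence of $H^1$ regularity; see \cite{Caz}. We quote three further facts.

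\begin{enumerate}
\item[(S1)] (Long-time perturbation theory; see \cite{Caz,HR}.) Let $V_0\in\mc S$. If $\psi_0$ is in $H^1$ or $\dot H^{1/2}$, and $\|e^{it\Delta}(\psi_0-V_0)\|_{L^8_t((0,\infty);L^4_x)}$ is small enough in terms of $V_0$, then the solution with data $\psi_0$ scatters in that space. Since $\|e^{it\Delta}f\|_{L^8_tL^4_x}\le C\|f\|_{\dot H^{1/2}}$, the set $\mc S$ is open.
\item[(S2)] (\cite[Theorems 2 and 3]{DR1}.) A solution with $M(\psi)=M(\phi)$, $E(\psi)=E(\phi)$ and $\|\nabla\psi(0)\|_2<\|\nabla\phi\|_2$ is global and scatters in at least one time direction.
\item[(S3)] (\cite{DR2}; see also \cite{Dinh}.) If $\sup_{0\le t<T_+}M(\psi)\|\psi(t)\|_4^4<M(\phi)\|\phi\|_4^4$, then $\psi(0)\in\mc S$.
\end{enumerate}

Fix $B\ge1$. Constants may depend on $B$ unless they are called absolute. An \emph{$\eps$-pair} $(\psi,w)$ consists of $w\in\mc W(B,\eps)$ and a solution $\psi$ such that
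\[
u=\psi-w\quad\text{satisfies}\quad\|u(0)-\phi\|_{H^1}\le\eps .
\]
The function $u$ solves $iu_t+\Delta u+|u|^2u=-F_w$, where $F_w=|\psi|^2\psi-|u|^2u$. By \eqref{tri},
\be\label{Fw}
\|F_w\|_{W^{1,6/5}}\le C\,(1+\|u\|_{H^1})^2\|w\|_{W^{1,\infty}} .
\ee
Hence, on a fixed compact interval and as $\eps\to0$, $u$ is close in $H^1$ to the solution of \eqref{NLS} with data $u(0)$.

Put $J=E+\frac12M$ and
\[
N(u)=\|u\|_4^4-\|\phi\|_4^4,\qquad \mc D(u)=|M(u)-M(\phi)|+|E(u)-E(\phi)| .
\]
The Pohozaev identities $\|\nabla\phi\|_2^2=3M(\phi)$ and $\|\phi\|_4^4=4M(\phi)$ give
\be\label{KN}
K(u)=2\big(E(u)-E(\phi)\big)-\tfrac14N(u).
\ee
Along a pair, $N$, $d$, $K$ and $\mc D$ are always evaluated at $u(t)$.

\subsection{Spectrum of the Hamiltonian}\label{spec}
The operator $\mc H$ has two simple eigenvalues $\pm\mu$, $\mu>0$, with Schwartz eigenfunctions $Y$ and $\bar Y$. Its generalized kernel is the tangent space at $\phi$ to the eight-dimensional manifold of standing waves, and $\mc H^2$ vanishes on it; see \cite{Wei,Sch}. There are no other eigenvalues and no threshold resonances. For the gap and the thresholds this follows from \cite{Sch} together with \cite{CHS,LiYang}. For embedded eigenvalues see \cite{MS,Kim}. Some of these proofs are computer-assisted. Thus
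\[
r=\lambda(r)Y+\lambda_-(r)\bar Y+P_0r+P_cr,
\]
where $P_0$ projects on the generalized kernel, and $\lambda$, $\lambda_-$, $P_0$ are given by pairings with Schwartz functions. By \cite{Sch,ES},
\be\label{disp}
\|e^{t\mc H}P_c\|_{2\to2}\le C,\qquad\|e^{t\mc H}P_c\|_{1\to\infty}\le C|t|^{-3/2}.
\ee

Write $z^\perp=z-\lambda(z)Y$. For $X=H^1$ or $\dot H^{1/2}$ and $t\ge0$,
\be\label{poly}
\|e^{t\mc H}z^\perp\|_X\le C(1+t)^2\|z^\perp\|_X .
\ee
Indeed, the bound $C(1+t)$ holds in $L^2$ by \eqref{disp}, in $H^1$ by conservation of $\langle Lz,z\rangle$, and in $H^{1/2}$ by interpolation. The low frequencies of $z\in\dot H^{1/2}$ are handled by Duhamel's formula relative to $\mc H_0=i(\Delta-1)$, since for them $(\mc H-\mc H_0)e^{t\mc H_0}z$ is bounded in $H^1$.

The orbit $G\phi$ is the set of minimizers of $\|u\|_{H^1}$ subject to $N(u)=0$, and minimizing sequences are compact modulo $G$; see \cite{Lions,Kwo}. Hence $L\ge0$ on $\{\phi^3\}^\perp$. Moreover $L\phi=-2\phi^3$ and $\ker L=\operatorname{span}(i\phi,\partial_k\phi)$ \cite{Wei,Kwo}. These facts give the standard coercivity bound
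\be\label{coer}
\langle Lz,z\rangle\ge c\|z\|_{H^1}^2-C\langle z,\phi^3\rangle^2\qquad\text{if }z\perp_{H^1}\ker L .
\ee
Now $\langle LY,Y\rangle=\mu\langle iY,Y\rangle=0$, $Y\notin\ker L$, and $\phi^3\perp\ker L$. So \eqref{coer} forces $\langle Y,\phi^3\rangle\ne0$. We normalize $\langle Y,\phi^3\rangle=1$.

\subsection{Variational bounds}
\begin{lemma}\label{var}
For all $u\in H^1$, with an absolute constant,
\[
\min(d(u),1)^2\le C\big((J(u)-J(\phi))_++N(u)^2\big).
\]
\end{lemma}
\begin{proof}
If the right side tends to zero along a sequence, then so does $d(u)$, by compactness of minimizing sequences. So we may assume that $d(u)$ is small, and that $u=\phi+z$ with $\|z\|_{H^1}=d(u)$ and $z\perp_{H^1}\ker L$. Then
\[
J(u)-J(\phi)=\tfrac12\langle Lz,z\rangle+O(d^3),\qquad N(u)=4\langle z,\phi^3\rangle+O(d^2),
\]
and \eqref{coer} applies.
\end{proof}

\begin{lemma}\label{drift}
There are $C$ and $N_0\ge1$ such that, for every $\eps$-pair,
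\begin{gather}
\|u\|_{H^1}^2\le C(1+N_+),\qquad K\le-N/8\quad\text{whenever }N\ge N_0,\label{large}\\
\mc D(t)\le C\eps^{1/2}\big(1+N(t)_+\big)+C\eps\int_0^t(N-1)_+ .\label{D}
\end{gather}
\end{lemma}
\begin{proof}
We have $\|\nabla\psi\|_2^2=2E(\psi)+\frac12\|\psi\|_4^4$, $\|w\|_{H^1}\le B$ and $\|w\|_4\le C\eps^{1/2}$. Hence $\|\nabla u\|_2^2\le\frac9{16}\|u\|_4^4+C$, which gives \eqref{large}. Next,
\begin{align*}
M(u)&=M(\psi)+M(w)-2\langle\psi,w\rangle,\\
E(u)&=E(\psi)+\tfrac12\|\nabla w\|_2^2+\langle\psi,\Delta w\rangle+\tfrac14\big(\|\psi\|_4^4-\|u\|_4^4\big).
\end{align*}
The last term is $O(\eps^{1/2}(1+N_+))$. For $v=w$ or $\Delta w$,
\[
\Big|\frac d{dt}\langle\psi,v\rangle\Big|=|\langle i|\psi|^2\psi,v\rangle|\le\|v\|_\infty\|\psi\|_2\|\psi\|_4^2\le C\|w\|_{W^{2,\infty}}\big(1+(N-1)_+\big).
\]
Integrate, using \eqref{defW} and $\mc D(0)\le C\eps$.
\end{proof}

In particular, for $\delta\le1$,
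\be\label{near}
|N|\le\delta\text{ on }[0,T]\quad\Longrightarrow\quad\mc D\le C\eps^{1/2},\quad d\le C(\delta+\eps^{1/4})\text{ on }[0,T].
\ee

\subsection{Blow-up}
The following is our one-pass theorem.

\begin{proposition}\label{blow}
For each $\delta\in(0,1]$ there is $\eps>0$ such that, if an $\eps$-pair has $N(t_1)\ge\delta$ for some $t_1$, then $N>0$ on $[t_1,T_+)$ and $T_+<\infty$.
\end{proposition}
\begin{proof}
We shall choose $\eta$ with $\sigma=\eta^2\le\delta/16$, and then $\eps$, so small that in particular $N(0)<\sigma$. We may take $t_1$ to be the first time at which $N=\delta$. Let $t_0$ be the last time before $t_1$ at which $N=\sigma$. Let $t_2$ be the first such time after $t_1$, or $T_+$ if there is none. We work on $[t_0,t_2]\cap[0,T_+)$, where $N\ge\sigma$, and put $I(t)=\int_{t_0}^tN$.

There is $C_2$, depending only on $B$, such that
\be\label{good}
K\le-N/8,\qquad(1+\|\nabla u\|_2)(d+\sigma)\le C_2N
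\ee
at each time when $N\ge N_0$ or $\mc D\le\sigma^2$. If $N\ge N_0$, this follows from \eqref{large}. If $N\le N_0$ and $\mc D\le\sigma^2$, then $u$ is bounded in $H^1$, and \eqref{good} follows from \eqref{KN} and Lemma \ref{var}.

Apply Proposition \ref{virial} with $\theta=1/(8C_2)$ and with $B$ enlarged so as to bound $M(\psi)$ and $|E(\psi)|$. Write $A(t)=A(\psi(t))$. As long as \eqref{good} holds,
\be\label{mono}
A(t)\le A(t_0)-I(t)/8 .
\ee

We claim that \eqref{good} holds throughout. If $N\le N_0$ and $I\le\eps^{-1/2}$, then \eqref{D} gives $\mc D\le C\eps^{1/2}\le\sigma^2$. So if the claim fails, there is a first time $t_3$ at which both $N\le N_0$ and $I\ge\eps^{-1/2}$, and \eqref{mono} is valid up to $t_3$. But $|A(t_0)|+|A(t_3)|\le C/\eta$ by \eqref{V1} and \eqref{large}. This is a contradiction for small $\eps$.

Suppose that $t_2<T_+$. At $t_0$ and $t_2$ we have $d+\eta^2\le C_2\eta^2$, so $|A|\le C_1C_2\eta$ there. By \eqref{mono}, $I(t_2)\le16C_1C_2\eta$. On the other hand, on $[0,t_1]$ the function $u$ is bounded in $H^1$ and $u_t$ is bounded in $H^{-1}$. Interpolating and using $H^{3/4}\subset L^4$, we get $|N(t)-N(t')|\le C|t-t'|^{1/8}$ there. Hence $I(t_1)\ge c\delta^9$. Choosing $\eta$ small in terms of $B$ and $\delta$, we conclude that $t_2=T_+$.

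Finally, \eqref{mono}, \eqref{V1}, \eqref{large} and $N\ge\sigma$ give $I\le C_\eta N^{1/2}$. Thus $I'=N\ge C_\eta^{-2}I^2$ on $[t_1,T_+)$, with $I(t_1)>0$. This forces $T_+<\infty$.
\end{proof}

\subsection{Asymptotic stability}
\begin{proposition}\label{stab}
There is an absolute constant $\delta_0>0$, and for each $B$ there is $\eps>0$, with the following property. Let $w\in\mc W(B,\eps)$, let $\psi$ be a solution on $[0,T)$, and suppose that $u=\psi-w$ satisfies
\[
\|u\|_{H^1}\le B,\qquad\dist_{L^3}(u,G\phi)\le\delta_0\qquad\text{on }[0,T).
\]
Then $u=\fg(t)(\phi_{\pi(t)}+r)$, where $\fg(t)$ has $C^1$ parameters $\gamma$, $y$, and
\[
|\pi-(1,0)|+\|r\|_3\le C\delta_0,\qquad|\dot y|\le1,\qquad\|r\|_{L^2_tW^{1,6}_x}\le C(B).
\]
If $T=\infty$, then $\psi(0)\in\mc M$.
\end{proposition}
\begin{proof}
In this proof $C$ is absolute. The implicit function theorem provides $C^1$ parameters such that $P_0r=0$ and $|\pi-(1,0)|+\|r\|_3\le C\delta_0$. Since
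\[
\Delta\phi_\pi+|\phi_\pi|^2\phi_\pi=(\alpha^2+|\xi|^2)\phi_\pi+2i\xi\cdot\nabla\phi_\pi,
\]
the remainder solves
\be\label{req}
r_t=\mc Hr-i(\dot\gamma-1)r+\dot y\cdot\nabla r+F_0+F_1,
\ee
where
\begin{align*}
F_0&=-i(\dot\gamma-\alpha^2-|\xi|^2)\phi_\pi+(\dot y-2\xi)\cdot\nabla\phi_\pi-\dot\pi\cdot\partial_\pi\phi_\pi,\\
F_1&=i\big(|\phi_\pi+r|^2(\phi_\pi+r)-|\phi_\pi|^2\phi_\pi-2\phi^2r-\phi^2\bar r\big)+i\fg^{-1}F_w .
\end{align*}
Let $\rho=\|F_w\|_{W^{1,6/5}}$. By \eqref{Fw}, $\|\rho\|_{L^2_t\cap L^\infty_t}\le C(B)\eps\le\delta_0$. By H\"older's inequality,
\[
\|F_1\|_{W^{k,6/5}}\le C\delta_0\|r\|_{W^{k,6}}+\rho\qquad(k=0,1).
\]
Let $\Xi=|\dot\gamma-\alpha^2-|\xi|^2|+|\dot y-2\xi|+|\dot\pi|$, and apply $P_0$ to \eqref{req}. The terms $r_t$ and $\mc Hr$ drop out, and $\|P_0F_0\|_2\ge c\,\Xi$. We obtain
\[
\Xi\le C\delta_0\min(\|r\|_3,\|r\|_6)+C\rho .
\]
Hence $|\dot\gamma-1|+|\dot y|\le C\delta_0\le\min(\eps_*,1)$, and $\|F_0\|_{W^{1,6/5}}\le C\delta_0\|r\|_6+C\rho$. Applying $\lambda$ and $\lambda_-$ to \eqref{req} gives
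\[
|\dot\lambda-\mu\lambda|+|\dot\lambda_-+\mu\lambda_-|\le C\delta_0\|r\|_6+C\rho .
\]

Work on $[0,T']$ with $T'<T$. Integrate the equation for $\lambda$ backward from $T'$, and that for $\lambda_-$ forward from $0$. Since $|\lambda|+|\lambda_-|\le C\delta_0$,
\[
\|(1-P_c)r\|_{L^2_tL^2_x}\le C\delta_0\big(1+\|r\|_{L^2_tL^6_x}\big).
\]
Proposition \ref{strich} now gives $\|r\|_{L^2_tL^6_x}\le C(B)$, if $\delta_0$ is small. We then apply it to $\partial_kr$. The commutator $[\partial_k,\mc H]r$ in $L^{6/5}$ and $(1-P_c)\partial_kr$ in $L^2$ are both bounded by $C\|r\|_6$. So $\|\nabla r\|_{L^2_tL^6_x}\le C(B)$ as well, uniformly in $T'$.

Let $T=\infty$. Then
\[
(\partial_t-i\Delta)(\fg r)=\fg\big(2i\phi^2r+i\phi^2\bar r+F_0+F_1\big)\in L^2_tW^{1,6/5}_x .
\]
Therefore $\psi=\fg(t)\phi_{\pi(t)}+e^{it\Delta}f+o_{H^1}(1)$ for some $f\in H^1$. Since $\|e^{it\Delta}f\|_4\to0$,
\[
M(\psi)=\alpha(t)^{-1}M(\phi)+M(f)+o(1),\qquad P(\psi)=\xi(t)\alpha(t)^{-1}M(\phi)+P(f)+o(1).
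\]
Thus $\pi(t)$ converges, and \eqref{defM} holds.
\end{proof}

\subsection{Scattering}
Fix an absolute $\delta_1>0$ so small that $d(u)\le\delta_1$ implies $\dist_{L^3}(u,G\phi)\le\delta_0$, $|N(u)|\le1$ and $\|u\|_4\ge\frac12\|\phi\|_4$.

\begin{proposition}\label{scat}
Let $(\psi_n,w_n)$ be $\eps_n$-pairs with $\eps_n\to0$. Suppose that $d(u_n)\le\delta_1$ on $[0,T_n]$ and $N(u_n(T_n))\le-c<0$. Then, along a subsequence and modulo $G$, $u_n(T_n)$ converges in $H^1$ to some $V_0\in\mc S$, and $\psi_n(0)\in\mc S$.
\end{proposition}
\begin{proof}
On bounded intervals $u_n\to e^{it}\phi$, so $T_n\to\infty$. By \eqref{near}, $\mc D(u_n)\to0$ uniformly on $[0,T_n]$. Decompose $u_n$ as in Proposition \ref{stab}, and act by $G$ so that $\fg_n(T_n)$ is the identity.

The functions $u_n(T_n+\cdot)$ are bounded in $H^1$ and uniformly Lipschitz in $H^{-1}$. Along a subsequence they converge weakly in $H^1$, locally uniformly in $t\le0$, to some $V$. By Rellich's theorem and \eqref{Fw}, $V$ solves \eqref{NLS} on $(-\infty,0]$. Because $|\dot y_n|\le1$, the centres stay bounded on bounded intervals. Upper bounds for $d$ therefore pass to the weak limit. In particular $d(V(t))\le\delta_1$, so $V$ does not scatter as $t\to-\infty$.

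Given $R>1$, there is $t_n\in[T_n-R,T_n]$ with $\|r_n(t_n)\|_6\le CR^{-1/2}$. A direct expansion gives
\[
J(\phi_\pi+r)-J(\phi)=\frac{M(\phi)}{2\alpha}\big((\alpha-1)^2+|\xi|^2\big)+\frac12\|r\|_{H^1}^2+O(\|r\|_6)
\]
for $r$ bounded in $H^1$. Hence $d(u_n(t_n))^2\le CR^{-1/2}+o(1)$, and it follows that $\inf_{t\le0}d(V(t))=0$. By the conservation laws, $M(V)=M(\phi)$ and $E(V)=E(\phi)$.

Thus $u_n(T_n)\to V_0=V(0)$ strongly in $L^2$, hence in $L^4$, and hence, by convergence of the energies, in $H^1$. As $N(V_0)<0$ and $E(V_0)=E(\phi)$, we have $\|\nabla V_0\|_2<\|\nabla\phi\|_2$. By (S2), $V_0\in\mc S$. Finally,
\[
\|w_n\|_{L^8_tL^4_x}\le\big(B\|w_n\|_{L^4_tL^\infty_x}\big)^{1/2}\to0,
\]
so (S1) applies to $\psi_n(T_n)=u_n(T_n)+w_n(T_n)$.
\end{proof}

\subsection{The unstable cone}
Let $X$ be $H^1$ or $\dot H^{1/2}$; in the second case we take $w=0$. Set
\[
\mc C=\{z\ne0:\ \|z^\perp\|_X\le c_0|\lambda(z)|\},
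\]
with $c_0$ so small that $\frac12\le\langle z,\phi^3\rangle/\lambda(z)\le2$ on $\mc C$. Fix $\tau>0$ such that $\Theta=e^{\mu\tau}\ge8\Gamma$, where $\Gamma=C(1+\tau)^2\ge1$ is the bound in \eqref{poly}.

Let $\psi_1,\psi_2$ be solutions and $w\in\mc W(B,\eps)$. We call $\fg_k\in G$ a \emph{frame} at time $k\tau$ if
\[
\|\fg_k^{-1}(\psi_1-w)(k\tau)-\phi\|_X\le\delta_2,
\]
and we put $z_k=\fg_k^{-1}(\psi_2-\psi_1)(k\tau)$.

\begin{lemma}\label{cone}
Let $\delta_2$ and $\eps$ be small. Suppose that $\fg_k$, $\fg_{k+1}$ are frames and $\|z_k\|_X\le\delta_2$. Then $\psi_2$ exists up to time $(k+1)\tau$, and:
\begin{enumerate}
\item[(a)] if $z_k\in\mc C$, then $z_{k+1}\in\mc C$ and $\Theta/2\le\lambda(z_{k+1})/\lambda(z_k)\le2\Theta$;
\item[(b)] if $z_k\notin\mc C$, then $\|z_{k+1}^\perp\|_X\le2\Gamma\|z_k^\perp\|_X$.
\end{enumerate}
Both statements also hold, with no restriction on size, for solutions of the equation linearized along $\psi_1$.
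\end{lemma}
\begin{proof}
Let $o(1)$ refer to $\delta_2,\eps\to0$, and let
\[
\tilde z=e^{-i\tau}\fg_k^{-1}(\psi_2-\psi_1)((k+1)\tau).
\]
Then $\tilde z=e^{\tau\mc H}z_k+o(1)\|z_k\|_X$ in $X$. In $\dot H^{1/2}$ this is the $C^1$ dependence on the data. In $H^1$ it follows from \eqref{tri}, because for $0\le t\le\tau$ the functions $\fg_k^{-1}\psi_j(k\tau+t)-e^{it}\phi$ are bounded in $H^1$ and are $o(1)$ in $H^1+W^{1,\infty}$.

Now $z_{k+1}=\mathfrak h\tilde z$, where $\mathfrak h=e^{i\tau}\fg_{k+1}^{-1}\fg_k$. Since $\mathfrak h\phi=\phi+o(1)$, the parameters of $\mathfrak h$ are $o(1)$. So $\mathfrak h$ is an isometry of $X$ that changes $Y$ and the functional $\lambda$ by $o(1)$. Therefore
\[
\lambda(z_{k+1})=\Theta\lambda(z_k)+o(1)\|z_k\|_X,\qquad\|z_{k+1}^\perp\|_X\le\Gamma\|z_k^\perp\|_X+o(1)\|z_k\|_X .
\]
Both claims follow. The linearized case is identical.
\end{proof}

\begin{proposition}\label{local}
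For each $B$ there are $s_0,\eps'>0$ with the following property. For every $w\in\mc W(B,\eps')$ there is a $C^1$ function
\[
h_w:\{g\in H^1:\lambda(g)=0,\ \|g\|_{H^1}<\eps'\}\to(-s_0,s_0)
\]
such that, for $|s|\le s_0$, the function $\phi+w(0)+g+sY$ belongs to $\mc B$ if $s>h_w(g)$, to $\mc M$ if $s=h_w(g)$, and to $\mc S$ if $s<h_w(g)$. Moreover, $h_{\varsigma w}(g)$ is continuous in $(\varsigma,g)$ for $0\le\varsigma\le1$, and $h_0(0)=0$, $dh_0(0)=0$.
\end{proposition}
\begin{proof}
Take $X=H^1$ and choose, in this order, $\delta_3\ll\min(\delta_1,\delta_2)$, then $\delta\ll\delta_3$, then $\eps\ll\delta^4$.

\emph{Step 1: three alternatives.} Consider an $\eps$-pair. If $N\ge\delta$ at some time, then $\psi(0)\in\mc B$ by Proposition \ref{blow}. If $N\le-\delta$ at some time, then $N<\delta$ before that time, by the same proposition. So $d\le C\delta\le\delta_1$ until $N$ first equals $-\delta$, by \eqref{near}. Proposition \ref{scat}, applied to a hypothetical sequence of counterexamples, shows that $\psi(0)\in\mc S$ when $\eps$ is small.

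Otherwise $|N|<\delta$ on $[0,T_+)$, and we call the pair \emph{trapped}. Then $T_+=\infty$, $d\le C\delta$, and $\psi(0)\in\mc M$ by Proposition \ref{stab}.

Blow-up forces $N\to\infty$, by \eqref{large}. So among $\eps$-pairs it is equivalent to the open condition $\sup N>\delta$.

\emph{Step 2: exit along the cone.} Let $(\psi_1,w)$ be trapped and let $(\psi_2,w)$ be an $\eps$-pair. Choose frames with $\|\fg_k^{-1}u_1(k\tau)-\phi\|_{H^1}\le C\delta$ and $\fg_0$ the identity. Suppose that some $z_k$ lies in $\mc C$, with $|\lambda(z_k)|<\delta_3$. By Lemma \ref{cone}(a), at a later index we have $z_k\in\mc C$ and $\delta_3\le|\lambda(z_k)|\le2\Theta\delta_3$, with the same sign of $\lambda$. There
\[
N(u_2(k\tau))=4\langle z_k,\phi^3\rangle+O(\delta_3^2+\delta),
\]
which has the sign of $\lambda(z_k)$ and modulus greater than $\delta$. So $\psi_2$ blows up if $\lambda(z_k)>0$ and scatters if $\lambda(z_k)<0$.

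\emph{Step 3: the graph.} Let $s_0=\eps/(2\|Y\|_{H^1})$. Apply Step 2 with $\psi_1=e^{it}\phi$ and $w=0$. The solutions with data $\phi\pm s_0Y$ reach $\pm N>\delta$ in finite time. By continuous dependence, the same is true for the data $\phi+w(0)+g\pm s_0Y$ when $\|g\|_{H^1}<\eps'$ and $w\in\mc W(B,\eps')$, for some $\eps'\le\eps/2$.

Blow-up and scattering are open conditions, so some $s=h_w(g)\in(-s_0,s_0)$ gives a trapped pair. Step 2 with $z_0=(s-h_w(g))Y$ gives the asserted behavior for all other $s$. Openness also gives the continuity of $h_{\varsigma w}(g)$.

\emph{Step 4: regularity.} Write $h=h_w$. Fix $g_*$, the corresponding trapped solution $\psi_*$, and frames for it as in Step 2. Let $\Pi_k$ be the flow linearized along $\psi_*$ from time $0$ to time $k\tau$, followed by $\fg_k^{-1}$. By Lemma \ref{cone}(a), $\lambda(\Pi_kY)\ge(\Theta/2)^k$. Put $\ell_k(z)=\lambda(\Pi_kz)/\lambda(\Pi_kY)$.

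Fix $k$, let $g_1,g_2\to g_*$, and let $\psi_1,\psi_2$ be the corresponding trapped solutions. Then
\[
z_0=g_2-g_1+(h(g_2)-h(g_1))Y .
\]
We may use $\fg_0,\dots,\fg_k$ as the first frames for $\psi_1$. By Step 2, none of $z_0,\dots,z_k$ lies in $\mc C$. Hence $\|z_0\|_{H^1}\le C\|g_2-g_1\|_{H^1}$ and, by Lemma \ref{cone}(b),
\[
|\lambda(z_k)|\le C(2\Gamma)^k\|g_2-g_1\|_{H^1}.
\]
Since the flow is $C^1$, $z_k=\Pi_kz_0+o(\|z_0\|_{H^1})$. Dividing by $\lambda(\Pi_kY)$ and using $4\Gamma/\Theta\le\frac12$, we get
\[
|h(g_2)-h(g_1)+\ell_k(g_2-g_1)|\le\big(C2^{-k}+o(1)\big)\|g_2-g_1\|_{H^1}.
\]
Thus $\ell_k$ is Cauchy in norm on $\ker\lambda$, and $h$ is strictly differentiable at $g_*$, with derivative $-\lim\ell_k$. A function that is strictly differentiable at every point is $C^1$. For $\psi_*=e^{it}\phi$ and $\fg_k=e^{ik\tau}$ we have $\ell_k=\lambda$, so $dh_0(0)=0$.
\end{proof}

\subsection{Proof of the main result}
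\begin{proof}[Proof of Theorem \ref{main}]
Let $\psi(0)\in\mc M$. After a boost and a rescaling, \eqref{defM} holds with $\phi_\pi=\phi$. Take $B=\|f\|_{H^1}+1$, and take $s_0,\eps'$ from Proposition \ref{local}. Approximate $f$ by a Schwartz function $f_0$, and then choose $T$ large. We obtain
\[
\fg(T)^{-1}\psi(T)=\phi+w(0)+g+sY,\qquad w(t)=\fg(T)^{-1}e^{i(T+t)\Delta}f_0,
\]
with $w\in\mc W(B,\eps')$, $\lambda(g)=0$, $\|g\|_{H^1}<\eps'$ and $|s|<s_0$. The sets $\mc S$, $\mc B$, $\mc M$ are disjoint. So Proposition \ref{local} shows that near this point $\mc M$ is exactly a $C^1$ graph, with $\mc B$ above it and $\mc S$ below it. The time-$T$ flow is a diffeomorphism between neighborhoods of $\psi(0)$ and $\psi(T)$, and it preserves the three sets. This gives the local statement at $\psi(0)$.

The flow joins $\psi(0)$ to $\psi(T)$ inside $\mc M$. The path
\[
\varsigma\mapsto\phi+\varsigma w(0)+\varsigma g+h_{\varsigma w}(\varsigma g)Y,\qquad0\le\varsigma\le1,
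\]
joins $\phi$ to $\fg(T)^{-1}\psi(T)$ inside $\mc M$. Since the symmetry group is connected, so is $\mc M$.
\end{proof}

\subsection{Remaining results}
\begin{proof}[Proof of Theorem \ref{nine}]
Let $\psi_0\ne0$. After a boost and a rescaling, $M(\psi_0)=M(\phi)$ and $E(\psi_0)<E(\phi)+\eps_0/M(\phi)$. Let $\sigma$ be a small absolute constant and $\eps_0=\sigma^2M(\phi)$.

If $|N(\psi(t))|\le\sigma$ for some $t\in[0,T_+)$, then $d(\psi(t))\le C\sigma$ by Lemma \ref{var}, and Proposition \ref{local} applies with $w=0$. If $N<-\sigma$ on $[0,T_+)$, then $\psi_0\in\mc S$ by (S3).

In the remaining case $N>\sigma$ on $[0,T_+)$. Then $K\le-N/8$ by \eqref{KN}, and $1+\|\psi\|_{H^1}^2\le CN$ by the conservation laws. Proposition \ref{virial}, with $w=0$ and $\theta$ small, gives $\frac d{dt}A\le-N/8$ and $|A|\le CN^{1/2}$. As at the end of the proof of Proposition \ref{blow}, $T_+<\infty$.

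Negative times correspond to the data $\bar\psi_0$. For $\psi_0=\phi+aY+b\bar Y$ with $a,b$ small, the forward behavior is determined by the sign of $a-h_0(b\bar Y)$, and the backward behavior by the sign of $b-h_0(a\bar Y)$. These two functions are $C^1$ coordinates near $a=b=0$. So all nine combinations occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
We take $w=0$ and $B=1$, and use Lemma \ref{cone} in both spaces, with $\delta_3$ small as before. By \eqref{bec} and Lemma \ref{cone}(a) with $\psi_1=e^{it}\phi$, near $\phi$ the manifold $\mc N$ does not meet $\phi+\mc C$. Hence $Y$ is transverse to $\mc N$, and $\mc N$ is locally a graph over $\ker\lambda$ in the direction $Y$. Let $U_-$ be the side towards $-Y$.

(1) Let $\psi_n(0)=\psi_n^1(0)-s_nY$, where $\psi^1_n(0)\in\mc N$ tends to $\phi$ and $0<s_n\to0$. It suffices to show that $\psi_n$ scatters along a subsequence. By \eqref{bec} we can choose frames for $\psi_n^1$, starting with the identity, in which it is $o(1)$-close to $\phi$ at all times $k\tau$. The differences $z_k$ stay in $\mc C$ and grow. Let $k_n\to\infty$ be the first index with $\lambda(z_{k_n})\le-\delta_3$.

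Let $\Phi$ be the time-$\tau$ flow followed by multiplication by $e^{-i\tau}$, so that $\Phi(\phi)=\phi$. Fix $j$ and put $f_n=\fg_{k_n-j}^{-1}\psi_n((k_n-j)\tau)$. For $0\le m\le j$, the iterate $\Phi^mf_n$ equals $\fg_{k_n-j+m}^{-1}\psi_n((k_n-j+m)\tau)$, up to an element of $G$ that tends to the identity. So, for large $n$, all these iterates lie within $C\delta_3$ of $\phi$, and
\[
\|f_n-\phi\|_{\dot H^{1/2}}\le C(2/\Theta)^j+o(1),\qquad-3\Theta\delta_3\le\lambda(\Phi^jf_n-\phi)\le-\delta_3/2 .
\]
By Lemma \ref{cone}(a) in $H^1$ and the intermediate value theorem, there is $s'$ with $0<s'\le C(2/\Theta)^j$ such that
\[
\lambda\big(\Phi^j(\phi-s'Y)-\Phi^jf_n\big)=0,
\]
and such that $\Phi^m(\phi-s'Y)-\phi$, $0\le m\le j$, lie in the $H^1$ cone and have norm at most $C\delta_3$.

The difference $\Phi^m(\phi-s'Y)-\Phi^mf_n$ is outside the $\dot H^{1/2}$ cone for $m=j$. By Lemma \ref{cone}(a) it is outside that cone for all $m\le j$. By Lemma \ref{cone}(b),
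\[
\|\Phi^j(\phi-s'Y)-\Phi^jf_n\|_{\dot H^{1/2}}\le C(2\Gamma)^j\big((2/\Theta)^j+o(1)\big)\le C2^{-j}+o(1).
\]
Now let $j=j_n\to\infty$ slowly enough that the right side tends to zero. The $H^1$ solutions with data $\phi-s'_nY$ satisfy $d\le C\delta_3\le\delta_1$ on $[0,j_n\tau]$, and $N\le-\delta_3/2$ at the final time. By Proposition \ref{scat}, their final values converge in $H^1$, along a subsequence and modulo $G$, to some $V_0\in\mc S$. Then $\psi_n(k_n\tau)$ converges to $V_0$ in $\dot H^{1/2}$, modulo $G$, and (S1) applies.

(2) Let $\psi(0)\in U\cap\mc N\cap H^1$, with $U$ small. The solution is global in $H^1$. By \eqref{bec}, $\psi(t)=\fg(t)\phi+r$ with $\|r\|_3$ uniformly small. Hence
\[
\|\psi\|_4^4\le C+C\|r\|_3^2\|\nabla r\|_2^2,
\]
and conservation of mass and energy bounds $\|\psi\|_{H^1}$. Proposition \ref{stab}, in which $\delta_0$ is independent of $B$, gives $\psi(0)\in\mc M$.

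By Theorem \ref{main}, $\psi(0)$ is a limit of points of $\mc B$. These lie neither in $\mc N$ nor in $U_-$, so they lie in $U_+$. Finally, $\mc N\cap H^1$ is dense in $\mc N\cap U$, because $\mc N$ is a graph in the direction $Y\in H^1$.
\end{proof}

\section{The Virial Estimate}\label{vir}
\subsection{An obstacle problem}
Let $0<\kappa\le\eta<1$, and let $\mc L=\kappa^2-\partial_s^2$ on $\R$. The inverse of $\mc L$ is convolution with $e^{-\kappa|s|}/(2\kappa)$. For $0\le g\in L^1\cap L^2$, let $\nu$ be the unique minimizer in $H^1(\R)$ of
\[
\frac12\int(\nu'^2+\kappa^2\nu^2)+\int\nu_+-\int g\nu,
\]
and put $b[g]=g-\mc L\nu$. The next lemma is classical; compare \cite{BS}.

\begin{lemma}\label{obst}
We have $\nu\ge0$ and $0\le b\le1$. Almost everywhere, $b=1$ on $\{\nu>0\}$ and $b=g$ on $\{\nu=0\}$. If $b_k=b[g_k]$, then
\be\label{contr}
\int(b_1-b_2)_+\le\int(g_1-g_2)_+,\qquad\int(g_1-g_2)\,\mc L^{-1}(b_1-b_2)\ge0 .
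\ee
\end{lemma}
\begin{proof}
Replacing $\nu$ by $\nu_+$ does not increase the functional, so $\nu\ge0$. The Euler--Lagrange inequality gives $0\le b\le1$, and $b=1$ on $\{\nu>0\}$. Hence $\nu\in H^2_{loc}$, so $\nu''=0$ and $b=g$ almost everywhere on $\{\nu=0\}$.

Let $\zeta=\nu_1-\nu_2$. Then $\mc L\zeta+b_1-b_2=g_1-g_2$ and $\zeta(b_1-b_2)\ge0$. Test the equation against $\min((\zeta/h-1)_+,1)$, which has compact support, and let $h\downarrow0$. This gives
\[
\int_{\zeta>0}(b_1-b_2)_+\le\int_{\zeta>0}(g_1-g_2)_+ .
\]
Where $\zeta\le0$, either $\nu_2>0$ and then $b_1\le b_2$, or $\nu_1=\nu_2=0$ and then $b_1-b_2=g_1-g_2$. This proves the first inequality. Taking $g_2=0$ shows that $b\in L^1\cap L^\infty$. The second integral in \eqref{contr} equals
\[
\int(b_1-b_2)\mc L^{-1}(b_1-b_2)+\int\zeta(b_1-b_2)\ge0 .\qedhere
\]
\end{proof}

Let $\Lambda\ge1$ and $\eta_1=e^{-\Lambda}\eta$. For $0\le m\in L^1\cap L^2$ we define, following \cite{Yang}, the logarithmic average
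\[
a=a[m]=\frac1\Lambda\int_0^\Lambda b[e^vm/\eta]\,dv .
\]
Then $0\le a\le1$, $a=1$ almost everywhere on $\{m\ge\eta\}$, and
\be\label{aL1}
\|a[m]\|_1\le\|m\|_1/\eta_1,\qquad\|a[m_1]-a[m_2]\|_1\le\|m_1-m_2\|_1/\eta_1 .
\ee

\begin{lemma}\label{fisher}
If $m\in W^{1,1}$, then $a\in W^{1,1}$ and
\[
\int\max(m,\eta_1)\,|a'|^2\le\frac1\Lambda\int_{m>0}\frac{|m'|^2}m .
\]
\end{lemma}
\begin{proof}
Let $\varrho>0$, $v\in[0,\Lambda]$ and $\zeta=e^{-v}\eta$. At points where $b[m_2/\zeta]>b[e^\varrho m_1/\zeta]$, the second function is less than $1$. There $e^\varrho m_1<\zeta$, and so $\max(m_1,\eta_1)\le\zeta$. Use \eqref{contr} and average over $v$. Since $a[e^\varrho m_1]\le a[m_1]+\varrho/\Lambda$, we obtain
\[
\int\max(m_1,\eta_1)\big(a[m_2]-a[m_1]-\varrho/\Lambda\big)_+\le\int(m_2-e^\varrho m_1)_+ .
\]
Take $m_1=m$ and $m_2=m(\cdot\pm h)$, replace $\varrho$ by $h\varrho$, and divide by $h>0$. With $D^\pm_hf=(f(\cdot\pm h)-f)/h$, this gives
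\be\label{dq}
\int\max(m,\eta_1)\big(D_h^\pm a-\varrho/\Lambda\big)_+\le\int(D^\pm_hm-\varrho m)_+ .
\ee
As $h\to0$, the right side tends to $\int(\pm m'-\varrho m)_+$. This is small for large $\varrho$, because $m'=0$ almost everywhere on $\{m=0\}$. Also, $D_h^-a$ is a translate of $-D_h^+a$. Hence the difference quotients of $a$, which are bounded in $L^1$ by \eqref{aL1}, are uniformly integrable as $h\to0$. So $a\in W^{1,1}$. Apply Fatou's lemma in \eqref{dq} and add the two signs:
\[
\int\max(m,\eta_1)\big(|a'|-\varrho/\Lambda\big)_+\le\int(|m'|-\varrho m)_+ .
\]
Integrating over $\varrho\in(0,\infty)$ proves the lemma.
\end{proof}

\begin{lemma}\label{block}
Suppose that $\int_{-1}^1m\ge c_1$, where $0<c_1\le1$, and that $\eta\le c_1/32$. Then $a=1$ for $|s|\le c_1/(32\eta)$.
\end{lemma}
\begin{proof}
Let $R=c_1/(16\eta)$, so that $R\ge2$ and $\kappa R\le1$. Let $g=e^vm/\eta$. On $[-R,R]$ we have $\mc L\nu\ge m/\eta-1$, and $\nu\ge0$ at the endpoints. The Dirichlet Green function of $\mc L$ on this interval is
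\[
\frac{\sinh\kappa(R-\max(s,s'))\ \sinh\kappa(R+\min(s,s'))}{\kappa\sinh2\kappa R}.
\]
It is at least $R/16$ for $|s|,|s'|\le R/2$, and its integral in $s'$ is at most $R^2/2$. So for $|s|\le R/2$,
\[
\nu(s)\ge\frac{Rc_1}{16\eta}-\frac{R^2}2>0,
\]
and therefore $b[g]=1$ there.
\end{proof}

\subsection{Proof of Proposition \ref{virial}}
We choose the parameters in the order $\Lambda$, $\eta$, $\kappa$, $\eps$. Constants $C$ depend only on $B$.

\emph{The functional.} Fix a coordinate direction and write $x=(s,x')\in\R\times\R^2$. Put
\[
m=\int|\psi|^2dx',\quad p=\Ima\int\bar\psi\,\partial_s\psi\,dx',\quad q=\int|\partial_s\psi|^2dx',\quad n=\int|\psi|^4dx' .
\]
Let $a=a[m]$ and
\[
\omega=-\partial_s\mc L^{-1}a,\qquad\tilde a=\kappa^2\mc L^{-1}a,\qquad A_1(\psi)=\int\omega p\,ds .
\]
Then $\omega'=a-\tilde a$, and
\be\label{om}
\|\omega\|_\infty\le\tfrac12\|a\|_1,\quad\|\omega\|_1\le\|a\|_1/\kappa,\quad0\le\tilde a\le\tfrac\kappa2\|a\|_1,\quad|\tilde a''|\le\kappa^2 .
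\ee
Let $A$ be the sum of these functionals over the three directions. By \eqref{aL1}, it is continuous on $H^1$. So it suffices to prove the estimates for $H^\infty$ solutions, with $2B$ in place of $B$, and then to approximate.

\emph{Proof of \eqref{V1}.} Let $p_u$ be defined like $p$, with $u$ in place of $\psi$. The momentum density vanishes on $G\phi$, and $\|u\|_2\le C$. Hence $\|p_u\|_1\le Cd(u)$ and
\[
\Big|\int\omega p_u\Big|\le Ce^\Lambda\eta^{-1}d(u).
\]
By the last bound in \eqref{defW},
\[
\Big|\int\omega(p-p_u)\Big|\le C\eps\big(\|\omega\|_2\|u\|_{H^1}+\|\omega\|_1\big).
\]
Since $\|u\|_{H^1}\le C(1+d(u))$, this is at most $d(u)+\eta^2$ once $\eps$ is small in terms of $\Lambda,\eta,\kappa$.

\emph{The differential inequality.} The local conservation laws give
\[
m_t=-2p',\qquad p_t=-\big(2q-\tfrac12m''-\tfrac12n\big)' .
\]
Both $m$ and $p$ are $C^1$ in $t$ with values in $L^1$. By \eqref{aL1}, $a$ is locally Lipschitz in $t$ with values in $L^1$, and $A_1$ is locally Lipschitz in $t$. Let $[\,\cdot\,]$ denote the increment from $t$ to $t+h$, $h>0$. Then
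\[
\int[\omega]\,p=-\frac12\int m_t\,\mc L^{-1}[a]=-\frac1{2h}\int[m]\,\mc L^{-1}[a]+o(h)\le o(h),
\]
by the second inequality in \eqref{contr}. Therefore, for almost every $t$,
\begin{align}
\frac d{dt}A_1&\le\int(a-\tilde a)\big(2q-\tfrac12m''-\tfrac12n\big)\nonumber\\
&\le2\int aq-\frac12\int n+\frac12\int(1-a)n+\frac12\int a'm'+\frac12\int(\tilde an+\tilde a''m).\label{dA}
\end{align}

\emph{The error terms.} We write ``err'' for any quantity bounded by $o(1)(1+\|\nabla u\|_2^2)$, where $o(1)\to0$ as $\kappa,\eps\to0$ with $B,\Lambda,\eta$ fixed. Conservation of energy gives $\|\psi\|_4^4\le C(1+\|\nabla u\|_2^2)$. So the last integral in \eqref{dA} is err, by \eqref{om}. Since $\|w\|_4\le C\eps^{1/2}$, we have $\int n=\|u\|_4^4+\mathrm{err}$. By \eqref{defW},
\[
\int aq\le\big(\|\partial_su\|_2+\eps\|a\|_1^{1/2}\big)^2=\|\partial_su\|_2^2+\mathrm{err}.
\]

Let $\Omega=\{s:a(s)<1\}$ and $D=\|\nabla u\|_{L^2(\Omega\times\R^2)}$. On $\Omega$ we have $m<\eta$. The two-dimensional Gagliardo--Nirenberg inequality gives $n\le Cm\int|\nabla_{x'}\psi|^2dx'$. Hence
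\[
\int(1-a)n\le C\eta D^2+C\eps^2\|m\|_1\le C\eta\|\nabla u\|_2D+\mathrm{err}.
\]
Next, $|m'|^2\le4mq$, and $|m'|\le2m^{1/2}\big(\|\partial_su(s)\|_{L^2_{x'}}+\eps\big)$. Since $a'=0$ almost everywhere outside $\Omega$, Lemma \ref{fisher} gives
\[
\int|a'm'|\le2\|m^{1/2}a'\|_2D+2\eps\|a'\|_2\|m\|_1^{1/2}\le4\Lambda^{-1/2}\|\nabla\psi\|_2D+\mathrm{err}.
\]

It remains to bound $D$. We claim that
\be\label{Dd}
D\le C\big(d(u)+e^{-c/\eta}\big).
\ee
If $d(u)$ exceeds a small absolute constant, then $D\le\|\nabla u\|_2\le Cd(u)$. Otherwise, after acting by $G$, we have $\|u-\phi\|_{H^1}=d(u)$. For small $\eps$, $\int_{-1}^1m$ is then bounded below by an absolute constant. By Lemma \ref{block}, $\Omega\subset\{|s|\ge c/\eta\}$, and \eqref{Dd} follows from the exponential decay of $\nabla\phi$.

Summing \eqref{dA} over the three directions, we arrive at
\[
\frac d{dt}A\le2K(u)+C\big(\Lambda^{-1/2}+\eta\big)(1+\|\nabla u\|_2)\big(d(u)+e^{-c/\eta}\big)+\mathrm{err}.
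\]
Choose $\Lambda$, and then $\eta_0$, so that $C(\Lambda^{-1/2}+\eta)\le\theta/2$ and $e^{-c/\eta}\le\eta^2$ for $\eta<\eta_0$. Since $1+\|\nabla u\|_2\le C\eta^{-2}(d(u)+\eta^2)$, the term err is absorbed when $\kappa$, and then $\eps$, are small. This proves \eqref{V2}. \qed

\section{Linear Estimates}\label{lin}
\begin{proof}[Proof of Proposition \ref{strich}]
We follow the idea of \cite{Bec3}. Let $Z=\langle x\rangle^3L^2$ and $Z'=\langle x\rangle^{-3}L^2$, so that $L^6\subset Z$ and $Z'\subset L^1\cap L^2$. Put $P_d=1-P_c$, $\mc H_0=i(\Delta-1)$, and
\[
\widetilde{\mc H}=\mc HP_c-P_d=\mc H_0+\mc V .
\]
Then $\mc V:Z\to Z'$ is bounded. Also $e^{t\widetilde{\mc H}}=e^{t\mc H}P_c+e^{-t}P_d$, so \eqref{disp} gives
\[
\|e^{t\widetilde{\mc H}}\|_{Z'\to Z}\le C\langle t\rangle^{-3/2}\qquad(t\ge0).
\]
Hence the Duhamel operator $\widetilde{\mc T}$ of $\widetilde{\mc H}$ is bounded from $L^2_tZ'$ to $L^2_tZ$.

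Let $\mc T_\beta$ be the Duhamel operator of $\mc H_0+i\beta_0(t)+\beta(t)\cdot\nabla$, and let $\mc T_0$ be that of $\mc H_0$. The propagator of the first operator is the free one composed with a translation and a phase, so it obeys the free Strichartz estimates. Since $\mc H=\mc H_0+\mc V+(\mc H+1)P_d$, we have
\be\label{duh}
r=r_1+\mc T_\beta\mc Vr,\qquad\|r_1\|_{L^2_tL^6_x}\le C\big(\|r(0)\|_2+\|F\|_{L^2_tL^{6/5}_x}+\|P_dr\|_{L^2_tL^2_x}\big).
\ee

Over a time interval of length $t$, the translation and the phase are at most $\eps_*t$. The explicit kernels of the two propagators therefore differ by at most
\[
Ct^{-3/2}\min\big(1,\eps_*(t+|x|+|x'|)\big).
\]
Using this Hilbert--Schmidt bound and unitarity, we see that their difference has norm at most
\[
C\min\big(1,\ t^{-3/2},\ \eps_*(1+t)t^{-3/2}\big)
\]
from $Z'$ to $Z$. The integral of this function over $t>0$ tends to zero with $\eps_*$. By Young's inequality, $\|\mc T_\beta-\mc T_0\|_{L^2_tZ'\to L^2_tZ}=o(1)$ as $\eps_*\to0$.

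Set $r_2=r_1+(\mc T_\beta-\mc T_0)\mc Vr$. Then $r-r_2=\mc T_0\mc Vr$ vanishes at $t=0$ and solves $(\partial_t-\widetilde{\mc H})(r-r_2)=\mc Vr_2$. So $r=r_2+\widetilde{\mc T}\mc Vr_2$, and
\[
\|r\|_{L^2_tZ}\le C\|r_2\|_{L^2_tZ}\le C\|r_1\|_{L^2_tL^6_x}+o(1)\|r\|_{L^2_tZ}.
\]
For small $\eps_*$ the last term is absorbed. Returning to \eqref{duh} and applying the endpoint Strichartz estimate to $\mc T_\beta\mc Vr$ completes the proof.
\end{proof}

\end{document}
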